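\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs,dsfont,enumerate}

\newtheorem{theorem2}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\h}{\mathfrak{h}}

\begin{document}

\title{Homological equivalence as specialization at the infinite place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Call a divisor in $\PP^m\times\PP^m$ positive if it is defined by a
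  Hermitian polynomial with positive values. First, we show that a
  $k$-cycle $\alpha$ on a smooth projective complex variety $X$ is
  homologically trivial if and only if, for $m=2k+1$, the cycle
  $\alpha\times[\mathrm{pt}\times\PP^m]$ is rationally equivalent to a
  cycle supported on $X\times D$ for some positive divisor $D$. As a
  consequence, homological equivalence is generated, via the action of
  correspondences, by the restrictions to positive divisors of the
  primitive classes of the varieties $\PP^m\times\PP^m$. Second, we
  show that every cohomology class of even degree becomes algebraic
  over an \'etale neighborhood of the real locus of
  $\PP^m\times\PP^m$. Finally, we show that, over a discretely valued
  field, the analogous condition on supports describes the kernel of
  the specialization map. For varieties with reduction of abelian
  type, this gives a local-global principle.
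\end{abstract}
\maketitle

%*********************************************************
\section*{Introduction}

Chow groups and motives have rational coefficients, and the motive of
a smooth projective variety $X$ is written $\h(X)$. We use the
covariant conventions of Vial \cite{Vial}. A class in $\CH_*(X\times
T)$ is \emph{supported on $X\times D$}, for a closed subset $D$ of
$T$, if it comes from $\CH_*(X\times D)$; equivalently, if it vanishes
on $X\times(T\smallsetminus D)$.

The conjectures around which \cite{Vial} is built, namely Murre's
conjecture (D), Kimura's finite-dimensionality conjecture
\cite{Kimura} and Voevodsky's smash-nilpotence conjecture
\cite{Voevodsky}, share a difficulty: one has to manufacture a
rational equivalence out of the vanishing of a cohomology class. The
usual ways of doing so require something of the variety: small Chow
groups \cite{BS}, a family with a simple total space \cite{Voisin}, or
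a surface with $p_g=0$ \cite{OAIBloch}. We give a way that applies to
every cycle on every smooth projective complex variety, and that loses
no information. We do not prove any of the three conjectures;
Remark \ref{R:gap} says where our method stops. \medskip

This paper has three sections. \medskip

\noindent\textbf{0.1.} Fix $m\geq1$ and let $P:=\PP^m\times\PP^m$,
with coordinates $(x,y)$ and hyperplane classes $h$ and $h'$. Thus
$h^m=[\mathrm{pt}\times\PP^m]$. Set
$$v:=h^m-h^{m-1}h'+\cdots+(-1)^mh'^m\ \in\CH^m(P).$$
A divisor $D\subset P_\C$ is \emph{positive} if it is the zero locus
of a polynomial $H(x,y)$ of bidegree $(e,e)$, $e\geq1$, such that
$H(x,\bar x)>0$ for all $x\neq0$. We write $\widetilde D$ for a
resolution of singularities of the disjoint union of the irreducible
components of $D$, and $v_D\in\CH_{m-1}(\widetilde D)$ for the
pull-back of $v$. Our main result is the following.

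\begin{theorem2}\label{T:main}
  Let $X$ be a smooth projective complex variety, let
  $\alpha\in\CH_k(X)$ and let $m\geq\min(\dim X,2k+1)$. The following
  are equivalent.
  \begin{enumerate}[\rm(i)]
  \item $\alpha$ is homologically trivial.
  \item $\alpha\times h^m\in\CH_{k+m}(X\times P)$ is supported on
    $X\times D$ for some positive divisor $D$.
  \item $\alpha=\Gamma_*v_D$ for some positive divisor $D$ and some
    $\Gamma\in\CH_{k+m}(\widetilde D\times X)$.
  \end{enumerate}
\end{theorem2}

Conditions (ii) and (iii) do not mention cohomology. They involve only
rational equivalence and an inequality, and the value $m=2k+1$ works
for all $X$. For $m=1$, condition (ii) defines algebraic equivalence;
see Proposition \ref{P:filtration}.

Griffiths' first examples \cite{Griffiths} of homologically trivial
cycles that are not algebraically trivial were obtained by restricting
a primitive algebraic class to a hypersurface section. The class $v$
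is primitive. Theorem \ref{T:main} thus says that Griffiths'
construction, performed on $\PP^m\times\PP^m$ alone and with singular
sections allowed, accounts for all homologically trivial cycles. In
terms of motives, it reads as follows.

\begin{theorem2}\label{T:ideal}
  The tensor ideal of homologically trivial morphisms of motives over
  $\C$ is generated by the morphisms $v_D:\mathds{1}\to\h(\widetilde
  D)(1-m)$, for $m\geq1$ and $D$ positive. In particular, all
  homologically trivial cycles on smooth projective complex varieties
  are smash-nilpotent if and only if the cycles $v_D$ are.
\end{theorem2}

Here is an outline of the proof of Theorem \ref{T:main}. The variety
$P_\C$ is the complexification of the Weil restriction of $\PP^m$ from
$\C$ to $\R$, and its real locus is
$$\Sigma:=\{(x,\bar x)\}\cong\PP^m(\C).$$
Condition (ii) says that $\alpha\times h^m$ vanishes over a Zariski
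neighborhood of $\Sigma$. On an \emph{affine} variety, Grauert's Oka
principle \cite{Grauert} allows one to move a homologically trivial
cycle off any compact set. We apply this to affine bundles over $X$,
of the kind introduced by Jouanolou \cite{Jouanolou}, which are finite
over an open subset of $P$. A finite-difference identity between
$m+1$ such bundles, Lemma \ref{L:difference}, brings the information
back to the projective variety $X$.

The approximation step is classical. Oka's principle was applied to
cycles on affine varieties by Cornalba--Griffiths \cite{CG}, and the
fact that algebraic vector bundles on a compact real affine variety
are isomorphic once they are topologically isomorphic is well known;
see \cite{Swan,BT,BBK}. What we add is the transfer to one model
$(P,\Sigma)$ which does not depend on $X$. The idea of describing the
Betti realization by algebraic functions near compact sets is due to
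Ayoub \cite{Ayoub}, who uses a complex built from polydiscs of all
dimensions. Archimedean and non-archimedean realizations are treated
on the same footing in \cite{Scholze}. \medskip

\noindent\textbf{0.2.} Theorem \ref{T:main} describes the kernel of
the cycle class map. Its image has a similar description. An
\emph{\'etale neighborhood} of $\Sigma$ is an \'etale morphism $U\to
P_\C$ together with a continuous section $\sigma:\Sigma\to U(\C)$.

\begin{theorem2}\label{T:etale}
  Let $X$ be a smooth connected projective complex variety of
  dimension $m$ and let $a\in H^{2p}(X,\Q)$. There are an \'etale
  neighborhood $(U,\sigma)$ of $\Sigma$ and a cycle
  $\zeta\in\CH^{p+m}(X\times U)$ such that
  $$(\mathrm{id}\times\sigma)^*\cl(\zeta)=a\times[\mathrm{pt}]
  \quad\text{in }H^{2p+2m}(X\times\Sigma,\Q).$$
  One can take for $U$ a Zariski neighborhood of $\Sigma$ if and only
  if $a$ is algebraic.
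\end{theorem2}

The Hodge conjecture is therefore a statement of descent from \'etale
to Zariski neighborhoods of $\Sigma$. The proof uses a simple case of
the approximation of holomorphic vector bundles by Nash bundles, for
which we refer to Demailly--Lempert--Shiffman \cite{DLS}. \medskip

\noindent\textbf{0.3.} Let $R$ be a discrete valuation ring with
uniformizer $\varpi$, fraction field $K$ and residue field $\kappa$,
of any characteristics. Put $q(x,y):=\sum_ix_iy_i$. We say that a
divisor $D\subset P_K$ is \emph{positive at $R$} if it is defined by a
polynomial $H\in R[x,y]$ of bidegree $(e,e)$, $e \geq 1$, with
$H\equiv q^e$ modulo $\varpi$. The next theorem explains our title.

\begin{theorem2}\label{T:spec}
  Let $\XX$ be smooth and projective over $R$, of relative dimension
  at most $m$, and let $\alpha\in\CH_k(\XX_K)$. Then the
  specialization of $\alpha$ vanishes in $\CH_k(\XX_\kappa)$ if and
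  only if $\alpha\times h^m$ is supported on $\XX_K\times D$ for some
  divisor $D$ which is positive at $R$.
\end{theorem2}

Over a number field, we thus have one condition on $\alpha$ at each
infinite place and one at each place of good reduction. Corollary
\ref{C:local-global} shows that the former agree with the latter at
places where the reduction has a motive of abelian type. That
corollary, and nothing else in this paper, depends on the Tate
conjecture for abelian varieties over finite fields, a proof of which
appears in the recent preprint \cite{OAICM}.

%*********************************************************
\vspace{7pt}
\section{Homological equivalence and positive divisors \\
  Proof of Theorems \ref{T:main} and \ref{T:ideal}}

\subsection{Two lemmas over an arbitrary field}\label{S:transfer}
Let $W\subset P$ be the open subset $\{q\neq0\}$. It is affine, being
the complement of an ample divisor, and the first projection
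$W\to\PP^m$ is a Zariski-locally trivial bundle of affine spaces.

Let $X$ be a smooth projective variety and let $f:X\to\PP^m$ be a
finite morphism. For $n\geq1$, let $f_n$ be the composite of $f$ with
the finite morphism $(x_0:\cdots:x_m)\mapsto(x_0^n:\cdots:x_m^n)$, and
set
$$X_n:=X\times_{f_n,\PP^m}W.$$
We write $i_n:X_n\hookrightarrow X\times W$ for the closed immersion,
and $p_n:X_n\to X$ and $\pi_n:X_n\to W$ for the projections. The
morphism $p_n$ is smooth and the morphism $\pi_n$ is finite. Hence
$X_n$ is smooth and affine. Finally, put
$$c_n:=(-1)^{n+1}\binom{m+1}{n}.$$

\begin{lemma}\label{L:difference}
  In $\CH^m(X\times W)$, we have $\sum_{n=1}^{m+1}c_n[X_n]=[X]\times
  h^m$.
\end{lemma}
\begin{proof}
  Let $\ell:=f^*h$, so that $f_n^*h=n\ell$. The graph of $f_n$ is the
  pull-back of the diagonal of $\PP^m$ under $f_n\times\mathrm{id}$,
  and $X_n$ is the preimage of this graph under the flat morphism
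  $X\times W\to X\times\PP^m$. Therefore $[X_n]=\Phi(n)$, where
  $$\Phi(t):=\sum_{i=0}^mt^i\,\ell^i\times h^{m-i}.$$
  The polynomial $\Phi$ has degree at most $m$, so its $(m+1)$-st
  finite difference is zero. This means that
  $\sum_{n=1}^{m+1}c_n\Phi(n)=\Phi(0)=[X]\times h^m$.
\end{proof}

\begin{lemma}\label{L:transfer}
  Let $\alpha\in\CH_k(X)$ and let $U\subseteq W$ be open. Assume that
  $p_n^*\alpha$ vanishes on $\pi_n^{-1}(U)$ for $1\leq n\leq
  m+1$. Then $\alpha\times h^m$ vanishes on $X\times U$.
\end{lemma}
\begin{proof}
  We have $p_n^*\alpha=i_n^*(\alpha\times[W])$. The projection formula
  gives $(i_n)_*p_n^*\alpha=(\alpha\times[W])\cdot[X_n]$, and Lemma
  \ref{L:difference} then gives
  $$\alpha\times h^m=\sum_{n=1}^{m+1}c_n\,(i_n)_*p_n^*\alpha
  \quad\text{in }\CH_{k+m}(X\times W).$$
  Proper push-forward commutes with restriction to open subsets, and
  $i_n^{-1}(X\times U)=\pi_n^{-1}(U)$. Each term on the right
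  therefore vanishes on $X\times U$.
\end{proof}

\subsection{Three lemmas over the complex numbers}
Until the end of Section \ref{S:etale}, the base field is $\C$. Since
$q(x,\bar x)>0$, the compact set $\Sigma$ lies in $W(\C)$.

Let $Y$ be a smooth affine variety. Then $Y(\C)$ is a Stein manifold
with the homotopy type of a finite CW-complex, and we shall use the
following two facts.
\begin{itemize}
\item Every topological complex vector bundle on $Y(\C)$ has a
  holomorphic structure, and two holomorphic vector bundles that are
  topologically isomorphic are holomorphically isomorphic
  \cite{Grauert}.
\item Every holomorphic function on $Y(\C)$ is a limit of regular
  functions, uniformly on compact sets. Indeed, embed $Y$ as a closed
  subvariety of an affine space. The function extends to an entire
  function by Cartan's Theorem B, and one truncates the Taylor series.
\end{itemize}

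\begin{lemma}\label{L:oka}
  Let $Y$ be a smooth affine variety, let $C\subset Y(\C)$ be compact,
  and let $\beta\in\CH^p(Y)$ have class zero in $H^{2p}(Y(\C),\Q)$.
  Then $\beta$ vanishes on a Zariski-open subset of $Y$ that contains
  $C$.
\end{lemma}
\begin{proof}
  The Chern character $K_0(Y)\otimes\Q\to\CH^*(Y)$ is an isomorphism
  \cite[Example 15.2.16]{Fulton}. Choose $\xi\in K_0(Y)$ and an
  integer $N>0$ with $\ch(\xi)=N\beta$. The image of $\xi$ in the
  topological $K$-theory of $Y(\C)$ has zero Chern character, and so
  is torsion. After replacing $\xi$ and $N$ by multiples, we may
  assume that this image is zero. Write $\xi=[E]-[F]$, with $E$ and
  $F$ algebraic vector bundles. After adding a trivial bundle to both,
  $E$ and $F$ are topologically isomorphic. There is thus a
  holomorphic isomorphism $\psi:E\to F$.

  As $Y$ is affine, $\mathcal{H}om(E,F)$ is a direct summand of some
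  $\OO_Y^s$. Approximate the $s$ coordinates of $\psi$ by regular
  functions and project to $\mathcal{H}om(E,F)$. This gives algebraic
  morphisms $\varphi:E\to F$ arbitrarily close to $\psi$ on $C$. Since
  $C$ is compact, such a $\varphi$ is invertible at each point of $C$
  once it is close enough to $\psi$. On the Zariski-open subset where
  $\varphi$ is invertible, $\xi$ vanishes, and hence so does
  $\beta=\frac1N\ch(\xi)$.
\end{proof}

\begin{lemma}\label{L:positive}
  Every Zariski-closed subset $Z$ of $P$ which is disjoint from
  $\Sigma$ is contained in a positive divisor. For every positive
  divisor $D$, the cycle $v_D$ is homologically trivial.
\end{lemma}
\begin{proof}
  Using the Segre embedding, write $Z$ as the common zero locus of
  polynomials $g_1,\ldots,g_r$ of the same bidegree $(b,b)$, $b\geq1$.
  Then $g_j^*(x,y):=\overline{g_j(\bar y,\bar x)}$ is a polynomial of
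  bidegree $(b,b)$. The polynomial $H:=\sum_jg_jg_j^*$ vanishes on
  $Z$, and $H(x,\bar x)=\sum_j|g_j(x,\bar x)|^2$ is positive because
  $Z$ misses $\Sigma$.

  For the second assertion, let $[\Sigma]\in H^{2m}(P,\Q)$ be the
  Poincar\'e dual of the compact oriented submanifold $\Sigma$. This
  class vanishes on $P(\C)\smallsetminus\Sigma$. The divisor $\{q=0\}$
  has class $h+h'$ and misses $\Sigma$, so
  $(h+h')\cdot[\Sigma]=0$. Now the kernel of multiplication by $h+h'$
  on $H^{2m}(P,\Q)$ is spanned by the class of $v$, as one sees in the
  basis $h^{m-j}h'^j$. Since $h^m\cdot[\Sigma]=\pm1$ and $h^m\cdot
  v=(-1)^m$, we get $\cl(v)=\pm[\Sigma]$. The map $\widetilde D(\C)\to
  P(\C)$ factors through $P(\C)\smallsetminus\Sigma$, so
  $\cl(v_D)=0$.
\end{proof}

The last lemma is standard. It is what makes $m$ independent of $X$.

\begin{lemma}\label{L:cut}
  Let $X$ be smooth and projective and let $\alpha\in\CH_k(X)$ be
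  homologically trivial. There are a smooth projective variety $Y$ of
  dimension at most $\min(\dim X,2k+1)$, a morphism $g:Y\to X$ and a
  homologically trivial $\beta\in\CH_k(Y)$ such that
  $g_*\beta=\alpha$.
\end{lemma}
\begin{proof}
  We may assume that $X$ is connected and that $\dim X>2k+1$. In this
  range, $\CH_k(X)$ is spanned over $\Q$ by the classes of smooth
  subvarieties, by Kleiman \cite[Theorem 5.8]{Kleiman}. Write
  $\alpha=\sum_ia_i[Z_i]$ with $Z_i$ smooth, and choose distinct
  points $t_i\in\PP^1$. Then $Z:=\bigcup_iZ_i\times\{t_i\}$ is a
  smooth closed subscheme of $X\times\PP^1$ of dimension $k$.

  In a smooth projective variety of dimension greater than $2k$, a
  smooth closed subscheme of dimension $k$ is contained in a smooth
  ample divisor \cite[Theorem 7]{AK}. Applying this repeatedly, we
  find a smooth $Y$ of dimension $2k+1$ with $Z\subset Y\subset
  X\times\PP^1$, obtained by taking successive smooth ample
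  divisors. By the Lefschetz hyperplane theorem, $H_{2k}(Y,\Q)\to
  H_{2k}(X\times\PP^1,\Q)$ is injective. The cycle
  $\beta:=\sum_ia_i[Z_i\times\{t_i\}]$ on $Y$ pushes forward to
  $\alpha\times[\mathrm{pt}]$, and is therefore homologically
  trivial. We take for $g$ the projection to $X$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
  (i) $\Rightarrow$ (ii). Condition (ii) is preserved by proper
  push-forward in the variable $X$. By Lemma \ref{L:cut}, we may thus
  assume that $\dim X\leq m$. A general linear projection then gives a
  finite morphism $f:X\to\PP^m$, and we use the notation of \S
  \ref{S:transfer}.

  Let $1\leq n\leq m+1$. The cycle $p_n^*\alpha$ on the smooth affine
  variety $X_n$ has zero cohomology class, and $\pi_n^{-1}(\Sigma)$ is
  compact because $\pi_n$ is finite. By Lemma \ref{L:oka}, there is a
  Zariski-closed subset $Z_n\subset X_n$, disjoint from
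  $\pi_n^{-1}(\Sigma)$, outside which $p_n^*\alpha$ vanishes. Again
  because $\pi_n$ is finite, $\pi_n(Z_n)$ is Zariski-closed in $W$. It
  misses $\Sigma$. Hence
  $$U:=W\smallsetminus\bigcup_{n=1}^{m+1}\pi_n(Z_n)$$
  is a Zariski-open subset of $P$ containing $\Sigma$, and
  $\alpha\times h^m$ vanishes on $X\times U$ by Lemma
  \ref{L:transfer}. By Lemma \ref{L:positive}, $P\smallsetminus U$ is
  contained in a positive divisor.

  (ii) $\Rightarrow$ (iii). Let $j:\widetilde D\to P$ be the natural
  morphism. Push-forward along a proper surjective morphism is
  surjective on Chow groups with rational coefficients. There is
  therefore a cycle $\Gamma\in\CH_{k+m}(\widetilde D\times X)$ with
  $(j\times\mathrm{id})_*\Gamma=(-1)^mh^m\times\alpha$. By the
  projection formula,
  $$\Gamma_*v_D=(\mathrm{pr}_X)_*\big((j\times\mathrm{id})_*\Gamma\cdot
  (v\times[X])\big)=(-1)^m\deg(h^m\cdot v)\,\alpha=\alpha.$$

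  (iii) $\Rightarrow$ (i). This follows from Lemma \ref{L:positive}.
\end{proof}

Note that the last two implications hold for every $m\geq1$.

\begin{proof}[Proof of Theorem \ref{T:ideal}]
  The morphisms $v_D$ are homologically trivial by Lemma
  \ref{L:positive}. Conversely, let $\phi:M\to N$ be homologically
  trivial and let $\phi^\sharp:\mathds{1}\to M^\vee\otimes N$ be its
  adjoint. Writing $M^\vee\otimes N$ as a direct summand of some
  $\h(X)(-k)$, we view $\phi^\sharp$ as a homologically trivial
  $k$-cycle on $X$. By Theorem \ref{T:main}, $\phi^\sharp$ factors
  through some $v_D$. By adjunction, $\phi$ factors as
  $$M\xrightarrow{\ \mathrm{id}\otimes v_D\ }M\otimes\h(\widetilde
  D)(1-m)\longrightarrow N.$$
  If $v_D^{\otimes r}=0$, it follows that $\phi^{\otimes r}=0$.
\end{proof}

\subsection{The dependence on $m$}
Let $F_m\CH_k(X)$ be the set of cycles satisfying condition (ii) of
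Theorem \ref{T:main} for a given $m\geq1$. A union of two positive
divisors is positive, so this is a subspace of $\CH_k(X)$. It is
preserved by correspondences, because their action on the first factor
of $X\times P$ commutes with restriction to open subsets of $P$.

Following Nori \cite{Nori}, let $A_j\CH_k(X)$ be the subspace spanned
by the images under correspondences of homologically trivial
$j$-cycles on smooth projective varieties. Thus $A_0$ consists of the
algebraically trivial cycles, and $A_k\CH_k(X)$ of the homologically
trivial ones.

\begin{proposition}\label{P:filtration}
  We have $F_m\subseteq A_{m-1}$ and $A_j\subseteq F_{2j+1}$. In
  particular, $F_1$ is algebraic equivalence.
\end{proposition}
\begin{proof}
  The first inclusion is the implication (ii) $\Rightarrow$ (iii),
  since $v_D$ is a homologically trivial $(m-1)$-cycle. The second
  follows from Theorem \ref{T:main} applied to $j$-cycles, and from
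  the stability of $F_{2j+1}$ under correspondences.
\end{proof}

Nori \cite{Nori} showed that, for each $k\geq1$, there are
homologically trivial $k$-cycles that do not lie in $A_{k-1}$. The
least $m$ for which Theorem \ref{T:main} holds for all $k$-cycles
therefore lies between $k+1$ and $2k+1$.

\begin{remark}\label{R:gap}
  Suppose that a positive divisor $D$ is smooth. By the Lefschetz
  hyperplane theorem, $\h(D)$ is the direct sum of Lefschetz motives
  and of a motive whose cohomology lies in the odd degree $2m-1$, and
  $v_D$ is a cycle on the latter summand. If $\h(D)$ is
  finite-dimensional, that summand is oddly finite-dimensional and
  $v_D$ is smash-nilpotent by \cite[Proposition 6.1]{Kimura}. Our
  proof, however, gives no control on the singularities of $D$. For
  this reason Theorem \ref{T:ideal} does not derive the
  smash-nilpotence of homologically trivial cycles from Kimura's
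  conjecture.
\end{remark}

%*********************************************************
\vspace{7pt}
\section{Cohomology classes and \'etale neighborhoods \\
  Proof of Theorem \ref{T:etale}}\label{S:etale}

We need to algebraize a vector bundle on a finite cover of $W$, using
an \'etale base change that comes from $W$ itself.

\begin{lemma}\label{L:nash}
  Let $\pi:Y\to W$ be finite and flat, with $Y$ smooth and connected,
  and let $E$ be a topological complex vector bundle on $Y(\C)$. There
  are an \'etale morphism $U\to W$, an open neighborhood $N$ of
  $\Sigma$ in $W(\C)$, a holomorphic section $\sigma:N\to U(\C)$ and
  an algebraic vector bundle $\mathcal{E}$ on $Y\times_WU$ whose
  pull-back to $\pi^{-1}(N)$ via $\sigma$ is topologically isomorphic
  to $E|_{\pi^{-1}(N)}$.
\end{lemma}
\begin{proof}
  Let $r$ be the rank of $E$ and let $\delta$ be the degree of
  $\pi$. Give $E$ a holomorphic structure. On a Stein manifold, every
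  holomorphic vector bundle is a direct summand of a trivial one. So
  $E$ is the image of a holomorphic idempotent
  $\epsilon:Y(\C)\to\mathrm{M}_s(\C)$. Choose a relatively compact
  open neighborhood $N$ of $\Sigma$; then $\pi^{-1}(N)$ is relatively
  compact. Let $B\in\mathrm{M}_s(\OO(Y))$ be uniformly close to
  $\epsilon$ on $\pi^{-1}(N)$. If it is close enough, then for all
  $z\in\pi^{-1}(N)$ the eigenvalues of $B(z)$ lie within $1/3$ of $0$
  or of $1$, and the spectral projector
  $$\epsilon'(z):=\frac1{2\pi i}\int_{|t-1|=1/2}(t-B(z))^{-1}\,dt$$
  is so close to $\epsilon(z)$ that
  $\epsilon'\epsilon+(1-\epsilon')(1-\epsilon)$ is invertible. This
  matrix conjugates $\epsilon$ to $\epsilon'$. Hence the image of
  $\epsilon'$ is isomorphic to $E$ over $\pi^{-1}(N)$.

  Let $\chi\in\OO(W)[T]$ be the characteristic polynomial of $B$
  acting on the vector bundle $\pi_*\OO_Y^s$, which has rank
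  $s\delta$. Let $U\to W$ be the scheme of factorizations $\chi=FG$,
  where $F$ and $G$ are monic of degrees $r\delta$ and $(s-r)\delta$
  and have invertible resultant. The Jacobian of $(F,G)\mapsto FG$ is
  the resultant up to sign, so $U\to W$ is \'etale.

  The roots of $\chi$ at $w\in N$ are the eigenvalues of the matrices
  $B(z)$, $z\in\pi^{-1}(w)$, each $z$ being counted with its
  multiplicity in the fiber. Exactly $r\delta$ of these roots are near
  $1$. Taking them as the roots of $F$ defines a continuous section
  $\sigma:N\to U(\C)$. It is holomorphic because $U\to W$ is \'etale.

  On $U$, write $aF+bG=1$ with $a,b\in\OO(U)[T]$. By the
  Cayley--Hamilton theorem, $F(B)G(B)=0$ on $Y\times_WU$. So
  $b(B)G(B)$ is an idempotent matrix of regular functions on
  $Y\times_WU$, and its value at $(z,\sigma(\pi(z)))$ is
  $\epsilon'(z)$. We take for $\mathcal{E}$ its image.
\end{proof}

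\begin{proof}[Proof of Theorem \ref{T:etale}]
  Choose a finite morphism $f:X\to\PP^m$. As $\dim X=m$, the morphisms
  $f_n$ are finite and surjective between smooth varieties, and so are
  flat. Thus $\pi_n:X_n\to W$ is finite and flat, and $X_n$ is smooth
  and connected. The Chern character is surjective on rational
  topological $K$-theory, so we may write
  $a=\sum_ja_j\ch_p(E_j)$, with $a_j\in\Q$ and with topological vector
  bundles $E_j$ on $X(\C)$.

  Apply Lemma \ref{L:nash} to the bundles $p_n^*E_j$, for $1\leq n\leq
  m+1$. By taking the fiber product of the resulting \'etale
  $W$-schemes and the intersection of the resulting open sets, we may
  assume that $U$, $N$ and $\sigma$ are the same for all $n$ and
  $j$. Let $\mathcal{E}_{n,j}$ be the corresponding bundles on
  $X_n\times_WU$, let $i_{n,U}:X_n\times_WU\hookrightarrow X\times U$
  be the closed immersion, and set
  $$\zeta:=\sum_{n=1}^{m+1}c_n\,(i_{n,U})_*\Big(\sum_ja_j
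  \ch_p(\mathcal{E}_{n,j})\Big)\ \in\CH^{p+m}(X\times U).$$
  The section $\sigma$ identifies $N$ with an open subset of $U(\C)$.
  Over this subset, the inner sum has cohomology class $p_n^*a$. Gysin
  maps commute with restriction to open subsets, so the projection
  formula and Lemma \ref{L:difference} give
  $$\cl(\zeta)|_{X\times N}=(a\times1)\cdot\sum_{n=1}^{m+1}c_n
  \cl(X_n)|_{X\times N}=a\times h^m.$$
  The restriction of $h^m$ to $\Sigma\cong\PP^m(\C)$ is the class of a
  point. This proves the first assertion.

  If $a=\cl(\alpha)$, we may take $U=P$ and $\zeta=\alpha\times
  h^m$. Conversely, assume that $U$ is Zariski-open in $P$. Then
  $\zeta$ extends to $X\times P$, where it takes the form
  $\sum_{i,j}\alpha_{ij}\times h^ih'^j$ with $\alpha_{ij}\in\CH^*(X)$.
  On $\Sigma$, we have $h'=-h$. Comparing K\"unneth components, we
  find $a=\sum_{i+j=m}(-1)^j\cl(\alpha_{ij})$.
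\end{proof}

%*********************************************************
\vspace{7pt}
\section{Specialization and motives of abelian type \\
  Proof of Theorem \ref{T:spec}}

\subsection{The kernel of specialization}
For $\mathscr{Y}$ smooth and quasi-projective over $R$, let
$\spe:\CH_*(\mathscr{Y}_K)\to\CH_*(\mathscr{Y}_\kappa)$ be the
specialization map. It commutes with flat pull-back and with the Chern
classes of vector bundles on $\mathscr{Y}$; see \cite[\S
20.3]{Fulton}. The proof below runs parallel to that of Theorem
\ref{T:main}, with Nakayama's lemma in place of Oka's principle, and
with $W_\kappa$ in place of $\Sigma$.

\begin{proof}[Proof of Theorem \ref{T:spec}]
  Assume first that $\alpha\times h^m$ is supported on $\XX_K\times
  D$, where $D$ is defined by $H\equiv q^e$. The open subscheme
  $\mathscr{U}:=\{H\neq0\}$ of $P_R$ has special fiber $W_\kappa$.
  Specializing on $\XX\times_R\mathscr{U}$, we find that
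  $\spe(\alpha)\times h^m$ vanishes on $\XX_\kappa\times W_\kappa$.
  Pull-back along the affine bundle $\XX_\kappa\times
  W_\kappa\to\XX_\kappa\times\PP^m$ is an isomorphism on Chow
  groups. Hence $\spe(\alpha)\times[\mathrm{pt}]$ vanishes on
  $\XX_\kappa\times\PP^m$, and $\spe(\alpha)=0$.

  Assume now that $\spe(\alpha)=0$. Embed $\XX$ in a projective space
  over $R$. By prime avoidance, there are $m+1$ forms of the same
  positive degree with no common zero on $\XX_\kappa$. By properness,
  lifts of these forms to $R$ have no common zero on $\XX$. They
  define a finite morphism $f:\XX\to\PP^m_R$. The construction of \S
  \ref{S:transfer}, carried out over $R$, gives affine schemes
  $\XX_n$, with morphisms $p_n:\XX_n\to\XX$ and finite morphisms
  $\pi_n:\XX_n\to W_R$.

  Since $\XX$ is regular, $K_0(\XX)\to K_0(\XX_K)$ is surjective. So
  there are $\xi\in K_0(\XX)$ and $N>0$ with $\ch(\xi_K)=N\alpha$.
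  Then $\ch(\xi_\kappa)=N\spe(\alpha)=0$, so that $\xi_\kappa$ is
  torsion. After passing to a multiple, we may assume that
  $\xi_\kappa=0$.

  Let $1\leq n\leq m+1$ and write $p_n^*\xi=[E]-[F]$. As $\XX_n$ is
  affine, after adding a trivial bundle to $E$ and $F$ there is an
  isomorphism $E_\kappa\cong F_\kappa$. It lifts to a morphism
  $\varphi:E\to F$, because $E$ is a projective module. The locus
  $Z_n\subset\XX_n$ where $\varphi$ is not invertible is closed and
  misses the special fiber, and $p_n^*\alpha$ vanishes on
  $(\XX_n\smallsetminus Z_n)_K$.

  The subset $Z:=\bigcup_n\pi_n(Z_n)$ is closed in $W_R$ and misses
  $W_\kappa$. By Lemma \ref{L:transfer}, $\alpha\times h^m$ vanishes
  on $\XX_K\times(W_K\smallsetminus Z)$. The ideal of $Z$ and the
  element $\varpi$ generate the unit ideal of $\OO(W_R)$. Hence some
  function of the form $1-\varpi G/q^e$, with $G\in R[x,y]$ of
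  bidegree $(e,e)$, vanishes on $Z$. The polynomial
  $$H:=q\,(q^e-\varpi G)$$
  defines a divisor which is positive at $R$ and which contains both
  $Z$ and $P_K\smallsetminus W_K$.
\end{proof}

\subsection{A local-global principle}
Kahn \cite[Th\'eor\`eme 1.10]{Kahn} proved that rational and numerical
equivalence agree, with rational coefficients, on a smooth projective
variety over a finite field whose motive is of abelian type and which
satisfies the Tate conjecture. By Milne \cite{Milne}, the Tate
conjecture for abelian varieties over finite fields follows from the
Hodge conjecture for abelian varieties with complex multiplication,
which is the main theorem of the preprint \cite{OAICM}.

\begin{corollary}\label{C:local-global}
  Let $K$ be a number field, let $R$ be the local ring of $K$ at a
  finite place, and fix an embedding $K\subset\C$. Let $\XX$ be smooth
  and projective over $R$, of relative dimension at most $m$. For
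  $\alpha\in\CH_k(\XX_K)$, consider the statements
  \begin{enumerate}[\rm(a)]
  \item $\alpha\times h^m$ is supported on $\XX_K\times D$ for some
    divisor $D$ which is positive at $R$;
  \item $\alpha_\C\times h^m$ is supported on $\XX_\C\times D$ for
    some positive divisor $D$.
  \end{enumerate}
  Then {\rm(a)} implies {\rm(b)}. Granting the Tate conjecture for
  abelian varieties over finite fields, {\rm(b)} implies {\rm(a)}
  whenever $\h(\XX_\kappa)$ is of abelian type; for instance, when
  $\XX$ is an abelian scheme or a product of curves.
\end{corollary}
\begin{proof}
  By Theorems \ref{T:spec} and \ref{T:main}, (a) says that
  $\spe(\alpha)=0$ and (b) says that $\alpha_\C$ is homologically
  trivial. Let $l$ be a prime invertible in $R$. By smooth and proper
  base change and the compatibility of specialization with cycle
  classes, (b) holds if and only if the geometric $l$-adic class of
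  $\spe(\alpha)$ is zero. Thus (a) implies (b).

  If (b) holds, then $\spe(\alpha)$ is numerically trivial. The Tate
  conjecture passes from abelian varieties to varieties whose motive
  is of abelian type. Kahn's theorem then gives $\spe(\alpha)=0$.
\end{proof}

\vspace{7pt}
\end{document}
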